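\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Exponential and faster growth of Sobolev norms\\
for Schr\"odinger maps on closed surfaces}
\author{Claude}
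\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Schr\"odinger maps from a closed surface to the $2$-sphere, conservation of
energy bounds the $H^1$ norm and leaves open whether the higher Sobolev norms of
a global solution can be unbounded. We prove that every closed oriented
Riemannian surface carries a smooth solution on $[0,\infty)$ whose $H^s$ norm
grows exponentially for every $s>1$. No symmetry is assumed. On surfaces with a
rotation of order four, such as the square torus and the round sphere, we obtain
growth like an iterated exponential of any given height. The solutions
concentrate harmonic spheres of degree two at a point. The proof uses an $L^2$
estimate for the linearized flow whose growth rate is set by the Hopf
differential, and a two-scale expansion in which the slowly decaying zero mode of
the bubble is solved for together with the radiation.
\end{abstract}

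\tableofcontents

\section{Introduction and main results}

Let $\Sigma$ be a closed, connected, oriented Riemannian surface. The
\emph{Schr\"odinger map equation} on $\Sigma$, or continuum Heisenberg
ferromagnet, is
\begin{equation}\label{eq:sm}
 \p_t u=u\times\Delta u,\qquad u(t):\Sigma\to\bS^2\subset\R^3 .
\end{equation}
Waves cannot leave a compact domain, and a basic question about a Hamiltonian
equation in this setting is whether energy can move to arbitrarily small scales.
In the form given by Bourgain \cite{Bo}, one asks whether a global smooth
solution can have unbounded Sobolev norms, and how fast they can grow. This paper
treats that question for \eqref{eq:sm}. We first collect the facts needed to
state the results.

\begin{itemize}
\item \textbf{Energy and local theory.}
Smooth solutions conserve $E(u)=\frac12\int_\Sigma|\nabla u|^2$. By Ding and Wang
\cite{DW}, smooth data generate a unique smooth solution on a time interval whose
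length depends only on a bound for the $H^6$ norm of the data. On this interval
each $H^k$ norm, $k\ge6$, is bounded in terms of its initial value. The same
holds backward in time, by the symmetry $u(t)\mapsto-u(-t)$.

\item \textbf{Static solutions.}
Identify $\R^3$ with $\C\times\R$, and put $e_3=(0,1)$ and
\[
 \Pi(v)=\frac{(2v,\,1-|v|^2)}{1+|v|^2},\qquad v\in\C\cup\{\infty\}.
\]
The differential $d\Pi$ turns multiplication by $i$ into $\Pi(v)\times$. If $f$
is meromorphic of degree $d$, then $\Pi(f)$ and $\Pi(\bar f)$ are harmonic maps of
energy $4\pi d$ \cite{BP}, hence static solutions. Our \emph{bubble} is
$\Pi(y^{-2})$, $y\in\C$, which has energy $8\pi$.

\item \textbf{The linearized flow.}
For a time-dependent map $U$ into $\bS^2$ define the \emph{error}
\[
 F(U)=U\times\p_tU+\Delta U+|\nabla U|^2U .
\]
It is tangent along $U$, and \eqref{eq:sm} says that $F(u)=0$. Let $P_U$ be the
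orthogonal projection onto $T_U\bS^2$. On tangent fields along $U$ let
$J=U\times$, let $D=P_U\p$ be the covariant derivative, and let
$\Delta_U=-D^*D$. Under a variation $h$ of $U$, the tangential part of the
variation of $F$ is
\begin{equation}\label{eq:lin}
 \cM_Uh=JD_th+\cL_Uh,\qquad \cL_U=\Delta_U+\tfrac12|\nabla U|^2-K_U .
\end{equation}
Here $K_Uh=\sum_j(h\cdot\p_jU)\p_jU-\frac12|\nabla U|^2h$ in an orthonormal
frame. This endomorphism is symmetric and trace-free, so it anticommutes with
$J$. The rest of $\cL_U$ is symmetric and commutes with $J$. Therefore, in
$L^2(\Sigma)$,
\begin{equation}\label{eq:L2}
 \ip{\cM_Uh}{Jh}=\tfrac12\tfrac{d}{dt}\|h\|^2-\ip{K_Uh}{Jh}.
\end{equation}

\item \textbf{The Hopf differential.}
In a coordinate $z$ in which the metric is $e^{2\gamma}|dz|^2$, put
$\Phi_U=\p_zU\cdot\p_zU$. The matrices $dU\,dU^T$ and $dU^TdU$ have the same
eigenvalues, which gives the first of the identities
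\begin{equation}\label{eq:hopf}
 |K_U|=2e^{-2\gamma}|\Phi_U|,\qquad
 \p_{\bar z}\Phi_U=\tfrac12e^{2\gamma}\big(F(U)-U\times\p_tU\big)\cdot\p_zU .
\end{equation}
The second follows by differentiation. In particular $K_U=0$ for $U=\Pi(f)$ and
$U=\Pi(\bar f)$.
\end{itemize}

Much is known about \eqref{eq:sm} when the domain is $\R^2$. Solutions of small
energy are global \cite{BIKT}. Harmonic maps of equivariance at least three are
asymptotically stable in their symmetry class \cite{GKT,GNT}, while
$1$-equivariant solutions can blow up in finite time \cite{MRR,Pe}. The work
closest to ours is that of Yin \cite{Yin}, who constructs $k$-equivariant bubble
towers on $\R^2$, concentrating in infinite time, for $k\ge3$. For related
constructions for wave maps see \cite{Je,HK,KP}; the finite-time towers of
\cite{KP} have scales of iterated exponential type.

On compact domains the growth question has been studied mainly for other
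equations. For the defocusing cubic Schr\"odinger equation on the square torus,
large finite growth was found in \cite{CKSTT}, and unbounded orbits were recently
constructed by Chen \cite{Ch}. Exponential growth occurs for some integrable
equations of Szeg\H{o} type \cite{Xu,Th}. We know of no earlier example of a
global smooth solution of \eqref{eq:sm} with unbounded Sobolev norms on any closed
surface.

Fix a point $o\in\Sigma$ and an oriented isothermal coordinate $z$ with $z(o)=0$
and $\gamma(0)=0$. Fix a radial cutoff $0\le\chi\le1$, supported in a coordinate
disc and equal to $1$ near $0$. By Riemann--Roch there are meromorphic functions
on $\Sigma$ with a zero of order exactly two at $o$. Our first theorem applies to
each of them.

\begin{theorem}[Exponential growth on every surface]\label{thm:1}
Let $f$ be meromorphic on $\Sigma$, with $\bar f=a\bar z^2+O(|z|^3)$ and $a\ne0$.
Put $\nu=16|a|/\pi$. There is a smooth solution $u$ of \eqref{eq:sm} on
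$[0,\infty)\times\Sigma$ such that
\begin{enumerate}
\item for every $s\ge1$ there is $C_s$ with
\[
 C_s^{-1}e^{(s-1)\nu t}\le\|u(t)\|_{H^s}\le C_se^{(s-1)\nu t},\qquad t\ge0;
\]
\item for some $\xi_0\in\C\setminus\{0\}$ and $\xi(t)=\xi_0e^{-\nu t}$,
\[
 u(t)-\Pi(\bar f)-\chi\big(\Pi(\xi(t)^2/z^2)-e_3\big)\to0
 \quad\text{in }H^1\text{ as }t\to\infty .
\]
\end{enumerate}
\end{theorem}

Multiplying $f$ by a constant, one obtains every $\nu>0$. On any sphere or torus
one can take $\deg f=2$, and then $E(u)=16\pi$.

Suppose next that $\Sigma$ has an isometry $\iota$ which fixes $o$ and rotates
$T_o\Sigma$ by $\pi/2$. Averaging over the powers of $\iota$, we can arrange that
$z\circ\iota=iz$ and $f\circ\iota=-f$. On the square torus $\C/(\Z+i\Z)$, for
example, $f$ can be any nonzero multiple of $1/\wp$.

\begin{theorem}[Iterated exponential growth]\label{thm:2}
In this situation, for every $n\ge2$ there is a smooth solution $u$ of
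\eqref{eq:sm} on $[0,\infty)\times\Sigma$ such that
\begin{enumerate}
\item for every $s>1$, with $\log^{(n)}$ the $n$-fold iterated logarithm,
\[
 \lim_{t\to\infty}\frac1t\log^{(n)}\|u(t)\|_{H^s}=2\nu ;
\]
\item there are $\xi_j(t)\in\C\setminus\{0\}$ such that
\[
 u(t)-\Pi(\bar f)
 -\chi\sum_{j\le n,\ j\ \mathrm{odd}}\big(\Pi(\xi_j^2/z^2)-e_3\big)
 -\chi\sum_{j\le n,\ j\ \mathrm{even}}\big(\Pi(\bar z^2/\xi_j^2)+e_3\big)\to0
\]
in $H^1$, where $j\ge1$. The scales $\la_j=|\xi_j|$ satisfy
\[
 \la_1=\la_1(0)e^{-\nu t},\qquad
 -\dot\la_{j+1}/\la_{j+1}=\big(16/\pi+o(1)\big)\la_j^{-2}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item On the square torus, no iterated exponential of fixed height bounds the
growth of all global smooth solutions. The same holds on $\R^d/\Z^d$ for every
$d\ge2$, by taking solutions that depend on two variables.
\item The solution in Theorem~\ref{thm:2} has energy $4\pi\deg f+8\pi n$, so the
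height grows with the energy. We obtain no upper bound on growth at fixed energy.
We also make no claim about small data or generic data.
\end{enumerate}
\end{remark}

We now describe the method. At an equivariant harmonic map on $\R^2$, the
linearized equation is a complex-linear Schr\"odinger equation with Hamiltonian of
the form $L_0^*L_0$. This factorization, and the use of the $L^2$ pairing with its
kernel to determine the modulation parameters, appear in the work of Gustafson,
Kang and Tsai \cite{GKT}. We use both for a map made of a holomorphic bubble and an
antiholomorphic background. By \eqref{eq:L2}, the failure of complex linearity is
then measured by $K_U$. If the bubble has scale $\la$, the potential in $\cL_U$ has
size $\la^{-2}$. However, \eqref{eq:hopf} shows that
\[
 \|K_U\|_{L^\infty}\le(c_*+o(1))\,|\dot\la|/\la,\qquad c_*<2 .
\]
The strict inequality matters, because the radiation emitted by the bubble has
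size $\la^2$. It lets us solve for the radiation from $t=\infty$ without any
dispersive estimate.

In Section~\ref{sec:dyn} we set up the ansatz, derive the law for the scale, and
prove this bound on $K_U$. Section~\ref{sec:linear} solves two linear problems, one
on the bubble and one on $\Sigma$. Without symmetry the bubble has a zero mode that
decays only like $1/|y|$. This mode interacts with the radiation at leading order,
and we treat the two as one system.

In Section~\ref{sec:proof} we alternate between the two problems to remove the
error to all orders, and then prove the theorems. Alternating inner and outer
corrections is a known device; see \cite{KST,Pe,DPW}. The last of these papers
also deals with a $1/|y|$ mode, for the heat flow. The passage to an exact solution
is in Section~\ref{sec:exact}. It uses the backward compactness scheme of
\cite{Me,Ma}.

\begin{remark}[Notation]
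Unmarked norms and brackets are those of the real space $L^2(\Sigma)$. We write
$dx$ for Lebesgue measure in the coordinate $z$, and $\cL^0$ for the operator $\cL$
of the flat metric $|dz|^2$. The symbol $o(\cdot)$ refers to $t\to\infty$, and
initial times are increased without comment. When $\iota$ is present, a map or
field $g$ is called \emph{symmetric} if $g\circ\iota=Rg$, where
$R=\mathrm{diag}(-1,-1,1)$.
\end{remark}

\section{The dynamics near a concentrating bubble}\label{sec:dyn}

\subsection{Backgrounds and the scale}

Both theorems come from attaching one bubble to a given solution $\phi$. Suppose
that
\begin{equation}\label{eq:pin}
 \phi(t,o)=e_3,\qquad\nabla\phi(t,o)=0\qquad\text{for all }t .
\end{equation}
The equation and the constraint $|\phi|=1$ then give $\Delta\phi(t,o)=0$. Hence the
quadratic Taylor polynomial of $\phi-e_3$ has the form
\[
 h_2=\big(2a(t)\bar z^2+2b(t)z^2,\,0\big).
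\]

\begin{definition}
A smooth solution $\phi$ on $[T,\infty)\times\Sigma$ is \emph{admissible} if
\eqref{eq:pin} holds and
\begin{itemize}
\item[(A1)] $\inf|a|>0$, $a/|a|$ converges as $t\to\infty$, and
$\log|a(t)|=o\big(\int_T^t|a|\big)$;
\item[(A2)] each space-time derivative of $\phi$ is $O(|a|^C)$ for some $C$;
\item[(A3)] $\|K_\phi\|_{L^\infty}+\|\p_t\phi\|_{L^\infty}=o(|a|)$.
\end{itemize}
\end{definition}

The static map $\Pi(\bar f)$ of Theorem~\ref{thm:1} is admissible. From now on
$\phi$ is any admissible solution, and
\[
 A=\frac{16i}{\pi}a,\qquad\si=|A|.
\]

\begin{lemma}\label{lem:xi}
The equation
\begin{equation}\label{eq:ode}
 \dot\xi=A\bar\xi
\end{equation}
has a solution $\xi=\la e^{i\vartheta}$ such that $\vartheta$ converges,
$\dot\vartheta=o(\si)$, and $-\dot\la/\la=(1+o(1))\si$. If $a$ is constant, one can
take $\xi=\xi_0e^{-\si t}$.
\end{lemma}

\begin{proof}
Write $A=-\si e^{2i\beta}$ with $\beta(t)\to\beta_\infty$. The equation becomes
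\[
 \dot\la/\la=-\si\cos2(\vartheta-\beta),\qquad
 \dot\vartheta=\si\sin2(\vartheta-\beta).
\]
If $|\beta-\beta_\infty|\le\delta<\pi/8$ on $[t_0,\infty)$, then the interval
$|\vartheta-\beta_\infty|\le\delta$ is invariant backward in time there. Take a
subsequential limit of the solutions with $\vartheta(n)=\beta_\infty$, and then
integrate the first equation.
\end{proof}

By (A1) and (A2), every derivative of $\phi$ is $O(\la^{-\e})$ for every $\e>0$.

\subsection{Weighted classes}

Let $\rho=(\la^2+\operatorname{dist}(\cdot,o)^2)^{1/2}$. A smooth function $g$,
defined for large $t$, belongs to $\cS^{\alpha,\beta}$ if
\[
 |\p_t^j\nabla^kg|\le C_{j,k,\e}\,\la^{-\e}\rho^{\alpha-k}(\la/\rho)^\beta
 \qquad\text{for all }j,k\ge0,\ \e>0 .
\]
Thus $g$ has size $\la^\alpha$ on the bubble and size $\la^\beta$ away from $o$.
These are conormal classes of the kind used in \cite{Mel}. We write
$\cS^p=\cS^{p,p}$, also for functions of $t$ alone. For functions defined only in
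the coordinate disc, the bounds are required on $\operatorname{supp}\chi$.

The classes decrease as either index increases, and indices add under products.
The operator $\p_t$ preserves each class, and $\nabla$ lowers $\alpha$ by one. For
functions supported away from a fixed neighbourhood of $o$, the index $\alpha$ is
irrelevant. Moreover
\begin{equation}\label{eq:int}
 g\in\cS^{\alpha,\beta}\quad\Longrightarrow\quad
 \int_\Sigma g\in\cS^{\min(\alpha+2,\beta)} .
\end{equation}
We have $\xi\in\cS^1$ and $\phi-e_3\in\cS^{2,0}$.

For an $\R^3$-valued map $V$ with $|V|\ge\frac12$, set $F(V)=F(V/|V|)$. Then
\[
 F(V)=A_1(V)\p_tV+A_2(V)\Delta V+A_3(V)(\nabla V,\nabla V),
\]
and we extend the coefficients smoothly to $|V|<\frac12$. If $V\in\cS^0$ is bounded,
the product rule shows that the derivatives of $F$ satisfy
\begin{equation}\label{eq:rule}
 g_i\in\cS^{\alpha_i,\beta_i}\quad\Longrightarrow\quad
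 F^{(m)}(V)[g_1,\dots,g_m]\in\cS^{\sum\alpha_i-2,\ \sum\beta_i}.
\end{equation}
The contribution of $A_1(V)\p_tV$ is better by two in the first index. We apply
\eqref{eq:rule} to differences by integrating along segments.

From now on
\[
 y=z/\xi(t),\qquad Q=\Pi(y^{-2}),
\]
so that $Q-e_3\in\cS^{0,2}$. The main step of the paper is the following.

\begin{proposition}[Attaching a bubble]\label{prop:glue}
For every admissible $\phi$ there is a smooth solution $u$ of \eqref{eq:sm},
defined for large $t$, with
\begin{equation}\label{eq:glue}
 u-\phi-\chi(Q-e_3)\in\cS^{1,2},\qquad
 \|K_u\|_{L^\infty}+\|\p_tu\|_{L^\infty}\lec\si .
\end{equation}
If $\phi$ is symmetric, then so is $u$.
\end{proposition}

\subsection{Splitting the map}

For small $\theta\in\C^4$ let
\[
 Q_\theta=\Pi\Big(\frac{1+\theta_2+\theta_1y}{y^2-\theta_3y-\theta_4}\Big),
 \qquad \tilde Q_\theta=e_3+\chi(Q_\theta-e_3).
\]
The maps $Q_\theta$ are harmonic, smooth on the Riemann sphere of $y$, and equal to
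$e_3$ at $y=\infty$. Put
\[
 Z_j=d\Pi_{y^{-2}}(y^{-j}),\qquad 0\le j\le4 .
\]
For $j\ge1$ let $X_j$ be the derivative of $Q_\theta$ with respect to
$\operatorname{Re}\theta_j$. It equals $Z_j$ at $\theta=0$. The derivative with
respect to $\operatorname{Im}\theta_j$ is $Q_\theta\times X_j$.

By an \emph{approximation} we mean a map
\begin{equation}\label{eq:ansatz}
 U=V/|V|,\qquad V=\tilde Q_{\theta(t)}+(\phi-e_3)+w,
 \qquad\theta\in\cS^1,\quad w\in\cS^2 ,
\end{equation}
where $w$ is $\R^3$-valued. Since $|V|^2-1\in\cS^2$ and
$Q_\theta-Q\in\cS^{1,2}$, we have
\begin{equation}\label{eq:sizes}
\begin{gathered}
 U-\phi-\chi(Q-e_3)\in\cS^{1,2},\\
 U-\phi\in\cS^{0,2},\qquad U-Q_\theta\in\cS^{2,0},\qquad U-Q\in\cS^{1,0}.
\end{gathered}
\end{equation}
The zero modes of the bubble give the tangent fields
\[
 E_j=\frac{\chi P_UX_j}{\la|V|},\qquad
 Y[\ka]=\sum_{j=1}^4(\operatorname{Re}\ka_j+\operatorname{Im}\ka_j\,J)E_j,
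 \qquad\ka\in\C^4 .
\]
They satisfy $Y[i\ka]=JY[\ka]$, $|E_j|\lec\rho^{-1}$, and
\begin{equation}\label{eq:E}
\begin{aligned}
 E_1&\in\cS^{-1,0}, & E_1-\la^{-1}\chi Z_1&\in\cS^{0,0},\\
 E_j&\in\cS^{-1,1}, & E_j-\la^{-1}\chi Z_j&\in\cS^{0,1}\qquad(j\ge2).
\end{aligned}
\end{equation}
The same holds with $JE_j$ and $Q\times Z_j$ in place of $E_j$ and $Z_j$.

\begin{lemma}\label{lem:vary}
Let $U$ be an approximation and let $\ka(t)\in\cS^q$.
\begin{enumerate}
\item For any real $q$, both $Y[\ka]$ and $\cL_UY[\ka]$ belong to $\cS^{q-1,q}$.
\item Suppose that $q\ge2$ and $F(U)\in\cS^{q-1,q}$. Let $g\in\cS^{q+1,q}$ and
$\omega(t)\in\cS^q$ be $\R^3$-valued. Then there is an approximation $U^+$ with
$U^+-U\in\cS^{q-1,q}$ and
\[
 F(U^+)-F(U)-\cM_U\big(Y[\ka]+P_Ug+\omega\times U\big)\in\cS^{q,q+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In part 1 take $g=0$. Set
\[
 w'=|V|P_Ug+\la^{-1}\chi\sum_j\operatorname{Im}\ka_j\,
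 P_U\big((U-Q_\theta)\times X_j\big)\in\cS^{q+1,q}=\la^{q-1}\cS^{2,1}.
\]
Let $V_s=B_s+k_s$, where $B_s=\tilde Q_{\theta+s\ka/\la}$ and
$k_s=\phi-e_3+w+sw'$. By the choice of $w'$, the derivative of $V_s/|V_s|$ at $s=0$
is $Y[\ka]+P_Ug$. Write
\[
 F(V_s)=F(B_s)+\int_0^1F'(B_s+rk_s)k_s\,dr .
\]
For $m=1,2$ we have $\p_s^mB_s\in\la^{m(q-1)}\cS^{0,1}$. Near $o$ the map $B_s$ is
harmonic, so there $F(B_s)=B_s\times\p_tB_s$. Also $k_s\in\cS^{2,0}$. Hence
\eqref{eq:rule} gives
\begin{equation}\label{eq:ds}
 \p_s^mF(V_s)\in\la^{m(q-1)}\cS^{0,1},\qquad m=1,2 .
\end{equation}
This holds uniformly for $0\le s\le1$ if $q\ge2$. For $m=1$ and $s=0$ it holds for
every $q$, by linearity. Thus $\cM_UY[\ka]\in\cS^{q-1,q}$, and part 1 follows from
\eqref{eq:E}.

Let $q\ge2$. By \eqref{eq:ds}, the second-order Taylor remainder of $F(V_1)$ lies
in $\cS^{2q-2,2q-1}\subset\cS^{q,q+1}$. The normal part of the first variation is
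$-\big(F(U)\cdot(Y[\ka]+P_Ug)\big)U$, which lies in the same class.

Finally let $U^+$ be the image of $V_1/|V_1|$ under the rotation
$\exp(\omega\times)$. The rotation changes $V_1$ by an element of
$\cS^q\subset\cS^2$, so $U^+$ is an approximation. By rotation invariance it changes
the error by $U\times(\dot\omega\times U)$, modulo $\cS^{2q-1,2q}$. Rotation
invariance also gives
\begin{equation}\label{eq:rot}
 \cM_U(\omega\times U)=U\times(\dot\omega\times U)+P_U\big(\omega\times F(U)\big),
\end{equation}
and the last term is in $\cS^{2q-1,2q}$. This proves part 2.
\end{proof}

\subsection{Projections and the parameter equation}

For an approximation $U$ define the complex numbers
\[
 p_j(U)=\la^{-1}\int\chi\,F(U)\cdot(Z_j+i\,Q\times Z_j)\,dx,\qquad1\le j\le4 .
\]
If $F(U)\in\cS^{p-2,p}$, then \eqref{eq:int} gives $p_j(U)\in\cS^{p-1}$. The role
of \eqref{eq:ode} is to gain one order for the first approximation.

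\begin{lemma}\label{lem:first}
The approximation with $\theta=0$ and $w=0$ satisfies $F(U)\in\cS^{0,2}$ and
$p_j(U)\in\cS^2$ for $1\le j\le4$.
\end{lemma}

\begin{proof}
Put $k=\phi-e_3$. Since $F(\phi)=F(e_3)=0$,
\[
 F(U)=F(\tilde Q_0)+\int_0^1\big(F'(\tilde Q_0+sk)-F'(e_3+sk)\big)k\,ds .
\]
Both terms are in $\cS^{0,2}$. Modulo $\cS^{1,2}$ we may set $s=0$ in the integrand,
replace $k$ by $h_2$, and drop the terms of the integrand that contain time
derivatives. We may also replace $\tilde Q_0$ by $Q$, and the metric by $|dz|^2$.
As $h_2$ is harmonic, this gives
\begin{equation}\label{eq:first}
 F(U)-Q\times\p_tQ-\cL^0_Q(P_Qh_2)\in\cS^{1,2}
 \quad\text{on }\operatorname{supp}\chi .
\end{equation}
By \eqref{eq:int}, the remainder contributes $\cS^2$ to $p_j$.

The two explicit terms in \eqref{eq:first} satisfy $g(iz)=Rg(z)$. For such a field
the substitution $z\mapsto iz$ multiplies the integrand of $p_j$ by $-i^{\,j}$.
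These terms therefore contribute only to $p_2$.

We have $Q\times\p_tQ=d\Pi\big(2i(\dot\xi/\xi)y^{-2}\big)$ and
\[
 \int_\C|Z_2|^2\,dy=4\pi\int_0^\infty\frac{s^2\,ds}{(1+s^2)^2}=\pi^2 .
\]
So the first term contributes $2\pi^2i\,\bar\xi\dot\xi$ to $\la p_2$, modulo
$\cS^4$.

In the second term move $\cL_Q^0$ to the other factor. It annihilates $Z_2$ and
$Q\times Z_2$, so only the support of $\nabla\chi$ contributes. There
$Z_2=(2\xi^2/z^2,0)$ modulo $\cS^4$. The contribution to $\la p_2$ is therefore,
modulo $\cS^4$,
\[
 4\bar\xi^2\int_{z\ne0}(a\bar z^2+bz^2)\,\Delta(\chi\bar z^{-2})\,dx
 =8\pi a\bar\xi^2\int_0^\infty(r\chi''-3\chi')\,dr=32\pi a\bar\xi^2 .
\]
The two contributions add up to $2\pi^2i\,\bar\xi(\dot\xi-A\bar\xi)=0$.
\end{proof}

\subsection{An estimate for the Hopf differential}

Let
\[
 m(x)=\int_0^x\frac{s^2\,ds}{(1+s^2)^2},\qquad c_*=8\sup_{x>0}\frac{m(x)}x .
\]
The integrand is less than $\frac14$ for $s\ne1$, and $m(x)/x$ tends to $0$ at $0$
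and at $\infty$. Hence
\begin{equation}\label{eq:cstar}
 c_*<2 .
\end{equation}

\begin{lemma}\label{lem:K}
Let $U$ be an $\bS^2$-valued map such that $U-\phi-\chi(Q-e_3)$ and $F(U)$ belong to
$\cS^{1,2}$. Then $\|K_U\|_{L^\infty}\le(c_*+o(1))\si$. For each $c>0$, we have
$|K_U|=o(\si)$ uniformly on $\{\rho\ge c\sqrt\la\}$.
\end{lemma}

\begin{proof}
Put $\zeta=\xi^2$. A computation in the chart $\Pi$ gives
\[
 -\tfrac12(Q\times\p_tQ)\cdot\p_zQ
 =-\frac{2i\zeta\dot{\bar\zeta}}{z}\,\frac{|z|^4}{(|z|^4+\la^4)^2}
 =\p_{\bar z}\Phi_0,\qquad
 \Phi_0=-\frac{2i\zeta\dot{\bar\zeta}}{\la^2z^2}\,m(|y|^2).
\]
Since $|\dot\zeta|=2\si\la^2$, we have $2|\Phi_0|=8\si\,m(|y|^2)/|y|^2$.

Consider the quadratic differential $\Psi=\Phi_U-\Phi_\phi-\chi\Phi_0$. Write
$U=e_3+k+l+r$, where $k=\phi-e_3\in\cS^{2,0}$, $l=\chi(Q-e_3)\in\cS^{0,2}$ and
$r\in\cS^{1,2}$. Expand the right side of the second identity in \eqref{eq:hopf}.
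The terms containing only $k$ give $\p_{\bar z}\Phi_\phi$. Those containing only $l$
give $\p_{\bar z}(\chi\Phi_0)$ modulo $\cS^{0,2}$. Every other term contains $F(U)$,
or $r$, or both $k$ and $l$, and so lies in $\cS^{0,2}$. Thus
$\|\bar\p\Psi\|_{L^4}\lec\la^{1/2-\e}$.

Since $\Phi_Q=0$, the same expansion of $\p_zU\cdot\p_zU$ gives
$\Phi_U-\Phi_\phi\in\cS^{-1,2}$. Hence $\|\Psi\|_{L^1}\lec\la^{1-\e}$. The
Cauchy--Pompeiu formula in finitely many fixed charts now yields
\[
 \|\Psi\|_{L^\infty}\lec\|\Psi\|_{L^1}+\|\bar\p\Psi\|_{L^4}\to0 .
\]
Both claims follow from \eqref{eq:hopf}, (A3), $\gamma(0)=0$, and the boundedness
of $m$.
\end{proof}

\section{Linear estimates at the two scales}\label{sec:linear}

\subsection{The problem on the bubble}

\begin{lemma}\label{lem:inner}
Let $g\in\cS^{p-2,p}$ be tangent along $Q$ and supported in
$\operatorname{supp}\chi$. Suppose that
\[
 \int g\cdot(Z_j+i\,Q\times Z_j)\,dx=0,\qquad0\le j\le4 .
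\]
Then $\cL^0_Qh=g$ has a tangent solution $h\in\cS^p$.
\end{lemma}

\begin{proof}
Work in the variable $y$, in which $Q$ does not depend on $t$. By conformal
invariance we may regard $\cL_Q$ as an elliptic operator on the round Riemann
sphere. Since $Q$ is holomorphic, integration by parts gives
\[
 -\int\cL_Qh\cdot h=\int|D_1h+JD_2h|^2\,dy .
\]
So the kernel consists of the holomorphic sections of $Q^*T\bS^2$. This line bundle
has degree four, and $Z_0,\dots,Z_4$ form a complex basis of its sections. For
$r>1$, Fredholm theory gives a right inverse $L^r\to W^{2,r}\subset L^\infty$ on the
annihilator of the kernel. We normalize it to take values orthogonal to the kernel,
so that it does not depend on $r$.

In the flat variable $y$ the source is $\tilde g(t,y)=\la^2g(t,\xi y)$. It is
supported in $|y|\lec\la^{-1}$. Hence, for all $\e,\delta>0$,
\[
 |\p_t^j\nabla_y^k\tilde g|\lec\la^{p-\e-\delta}\langle y\rangle^{-2-\delta-k}.
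\]
Passing to the round metric multiplies the source by a constant times
$\langle y\rangle^4$. The result lies in $L^r$ for $r>1$ close to $1$. Therefore
$|\p_t^jh|\lec\la^{p-\e-\delta}$, with $\p_t$ taken at fixed $y$. Interior estimates
on discs of radius comparable to $\langle y\rangle$ gain a factor
$\langle y\rangle^{-1}$ for each $y$-derivative. Returning to $z$ gives
$h\in\cS^p$.
\end{proof}

\subsection{The radiation and the zero modes}

Let $U$ be an approximation with $F=F(U)\in\cS^{q-1,q}$, where $q\ge2$. We separate
the two scales by the cutoff
\[
 \eta=1-\chi(z/\sqrt\la)\in\cS^0 .
\]
On its support, $U-\phi$ obeys the bounds of $\cS^1$. Define tangent fields along
$\phi$ by
\[
 \hat E_j=\eta P_\phi E_j,\qquad
 \hat Y[\ka]=\sum_j(\operatorname{Re}\ka_j+\operatorname{Im}\ka_j\,J)\hat E_j,\qquad
 \Gamma[\ka]=\eta P_\phi\cL_UY[\ka].
\]
On these fields $J$ and $D$ refer to $\phi$. We look for a tangent field $h$ along
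$\phi$ and a curve $\ka(t)\in\C^4$ such that
\begin{gather}
 \cM_\phi h+JD_t\hat Y[\ka]+\Gamma[\ka]=-\eta P_\phi F,\label{eq:O}\\
 \ip{\cM_UY[\ka]}{Y[\ka']}+\ip{JD_th}{\hat Y[\ka']}+\ip h{\Gamma[\ka']}
 =-\ip F{Y[\ka']}\quad\text{for all }\ka'\in\C^4 .\label{eq:G}
\end{gather}
The first equation removes the error outside the radius $\sqrt\la$. The second
removes its components along the zero modes.

\begin{proposition}\label{prop:outer}
The system \eqref{eq:O}--\eqref{eq:G} has a solution with
\[
 \ka\in\cS^q,\qquad h=\omega(t)\times\phi+g,\qquad\omega\in\cS^q,\quad
 g\in\cS^{q+1,q}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: the norm.}
For $X=(h,\ka)$ and $X'=(h',\ka')$ put
\[
 \mathfrak b(X,X')=\ip h{h'}+\ip{\hat Y[\ka]}{h'}+\ip h{\hat Y[\ka']}
 +\ip{Y[\ka]}{Y[\ka']} .
\]
Let $\Lambda=\log(1/\la)$ and $|\ka|_*^2=\Lambda|\ka_1|^2+\sum_{j\ge2}|\ka_j|^2$.
Since $\|\hat Y[\ka]-\eta Y[\ka]\|\lec\la^{1-\e}|\ka|$,
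\begin{equation}\label{eq:norm}
 \mathfrak b(X,X)=\|h+\hat Y[\ka]\|^2+\int(1-\eta^2)|Y[\ka]|^2+o(1)|\ka|^2 .
\end{equation}
The complex lines spanned by the $Z_j$ are orthogonal on each circle
$|y|=\mathrm{const}$. Also $|Z_1|\sim2/|y|$ at infinity, while $Z_j\in L^2(dy)$ for
$j\ge2$. By \eqref{eq:E}, the integral in \eqref{eq:norm} is therefore comparable to
$|\ka|_*^2$, and $\|Y[\ka]\|\lec|\ka|_*$. Thus, for large $t$,
\[
 N(X):=\mathfrak b(X,X)^{1/2}\approx\|h\|+|\ka|_* .
\]

We also need to know that $\mathfrak b$ varies slowly. Let $\dot{\mathfrak b}$ be
its time derivative on pairs with $D_th=0$ and $\dot\ka=0$. We claim that
\begin{equation}\label{eq:bdot}
 |\dot{\mathfrak b}(X,X')|=o(\si)N(X)N(X').
\end{equation}
For $j\ge2$, \eqref{eq:E} gives $\|D_t\hat E_j\|\lec\la^{1/2-\e}$. It also shows
that every entry of the complex Gram matrix of the $E_j$, other than $\|E_1\|^2$, is
constant modulo $\cS^1$.

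It remains to consider $E_1$. We have $Z_1=(2/y,0)+O(|y|^{-3})$, and the leading
term $2/(\la y)=2e^{i\vartheta}/z$ does not involve $\la$. Lemma~\ref{lem:xi} and
(A3) therefore give
\[
 |\p_tE_1|\le o(\si)\rho^{-1}+C\si\la\rho^{-2}.
\]
Moreover $\p_t\eta=O(\si)$ is supported where $\rho\approx\sqrt\la$. Hence
\[
 \|D_t\hat E_1\|=o(\si)\Lambda^{1/2}+O(\si),\qquad
 \tfrac d{dt}\|E_1\|^2=o(\si)\Lambda+O(\si).
\]
Since $\Lambda\to\infty$, this proves \eqref{eq:bdot}.

\smallskip
\textbf{Step 2: the basic estimate.}
Put $JX=(Jh,i\ka)$ and $D_tX=(D_th,\dot\ka)$. The system can be written as
\begin{equation}\label{eq:weak}
 \mathfrak b(JD_tX,X')+\ip{\cL_\phi h}{h'}+\mathfrak e(X,X')=\ell(X')
 \quad\text{for all }X'.
\end{equation}
The form $\mathfrak e$ collects the terms containing $D_tE_j$, $D_t\hat E_j$,
$\cL_UY$ and $\Gamma$. By Lemma~\ref{lem:vary} with $q=0$, the forms $\mathfrak b$
and $\mathfrak e$ and all their time derivatives have norm $O(\la^{-\e})$. The
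functional $\ell$ and its time derivatives have norm $O(\la^{q-\e})$.

Take $X'=JX$; that is, pair \eqref{eq:O} with $Jh$ and take $\ka'=i\ka$ in
\eqref{eq:G}. By \eqref{eq:L2}, with $Y=Y[\ka]$,
\[
 \tfrac12\tfrac d{dt}N(X)^2=\ip{K_UY}{JY}+\ip{K_\phi h}{Jh}
 -\ip h{\Gamma[i\ka]-J\Gamma[\ka]}+\ell(JX).
\]
Since $\cL_UJ=J\cL_U+2JK_U$, Lemma~\ref{lem:K} gives
\[
 \|\Gamma[i\ka]-J\Gamma[\ka]\|\le2\|\eta K_UY\|+C\la^{1-\e}|\ka|=o(\si)N(X).
\]
The term with $K_\phi$ is $o(\si)N(X)^2$ by (A3). Lemma~\ref{lem:K} and
\eqref{eq:norm} give
\[
 |\ip{K_UY}{JY}|\le(c_*+o(1))\si\int_{\eta=0}|Y|^2+o(\si)\|Y\|^2
 \le(c_*+o(1))\si N(X)^2 .
\]
Thus any smooth solution of \eqref{eq:weak}, with any right side $\ell$, satisfies
\begin{equation}\label{eq:basic}
 \big|\tfrac d{dt}N(X)\big|\le(c_*+o(1))\si N(X)+\|\ell\| .
\end{equation}

\smallskip
\textbf{Step 3: existence and time derivatives.}
Multiply $F$ by a translate of a fixed time cutoff that vanishes for $t\ge T'$, and
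solve backward from $X(T')=0$. To see that this is possible, use the unknowns
$\tilde h=h+\hat Y[\ka]$ and $\ka$. Then \eqref{eq:O} is a linear Schr\"odinger
equation for $\tilde h$, with a smooth source depending linearly on $\ka$. Substitute
it in \eqref{eq:G}, and move $\cL_\phi$ onto $\hat Y[\ka']$. This gives an ordinary
differential equation for $\ka$ whose right side is a bounded affine function of
$(\tilde h,\ka)\in L^2\times\C^4$. Its leading matrix is invertible by Step~1. So we
have a smooth finite-rank perturbation of a Schr\"odinger equation, and it has a
unique smooth solution.

Let $X^{(j)}=D_t^jX=(h_j,\p_t^j\ka)$. We show by induction on $j$ that
\begin{equation}\label{eq:Xj}
 N(X^{(j)})\lec\la^{q-\e}\quad\text{for every }\e>0,
\end{equation}
uniformly in $T'$. The commutator $[D_t,\cL_\phi]$ has order one, with coefficients
in $\cS^0$. Differentiating \eqref{eq:weak} and using \eqref{eq:bdot}, we see that
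$X^{(j)}$ solves \eqref{eq:weak} with a right side of norm at most
\[
 o(\si)N(X^{(j)})+C\la^{q-\e}
 +C\la^{-\e}\sum_{i<j}\big(N(X^{(i)})+\|h_i\|_{H^1}\big).
\]
For $i<j$, differentiate \eqref{eq:O} $i$ times. Elliptic estimates and the
induction hypothesis give
$\|h_i\|_{H^2}\lec\la^{-\e}\big(N(X^{(j)})+\la^q\big)$. Interpolating with
$\|h_i\|\lec\la^{q-\e}$, we obtain for every $\delta>0$
\[
 \la^{-\e}\|h_i\|_{H^1}\le\delta N(X^{(j)})+C_\delta\la^{q-4\e}.
\]
Fix $c_1\in(c_*,2)$, using \eqref{eq:cstar}, and recall that $\inf\si>0$. After
renaming $\e$, \eqref{eq:basic} gives, for large $t$,
\[
 -\tfrac d{dt}N(X^{(j)})\le c_1\frac{|\dot\la|}{\la}N(X^{(j)})+C\la^{q-\e}.
\]
Since $q\ge2>c_1$, integration from $T'$ gives
\[
 N(X^{(j)}(t))\lec\int_t^\infty\Big(\frac{\la(t)}{\la(t')}\Big)^{c_1}
 \la(t')^{q-\e}\,dt'\lec\la(t)^{q-\e}.
\]
Gronwall's inequality covers the remaining bounded time interval. This proves
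\eqref{eq:Xj}, and also $\|h_j\|_{H^2}\lec\la^{q-\e}$ for all $j$. Let $T'\to\infty$
along a subsequence. We obtain a solution with the same bounds. In particular
$\ka\in\cS^q$.

\smallskip
\textbf{Step 4: spatial regularity.}
Put $\omega=e_3\times h(t,o)$. Then $\omega\in\cS^q$, and $g=h-\omega\times\phi$
vanishes at $o$. By \eqref{eq:O} and \eqref{eq:rot}, $\cM_\phi g\in\cS^{q-1,q}$.
Since $g\cdot\phi=0$, this can be written as
\[
 \Delta g=-\phi\times\p_tg+\mathcal Bg+g_0,\qquad g_0\in\cS^{q-1,q}.
\]
Here $\mathcal B$ is a spatial operator of order one. Its coefficients and all their
derivatives are $O(\la^{-\e})$.

For $r>2$ we have $\|\p_t^jg_0\|_{L^r}\lec\la^{q-\e-1+2/r}$. The other terms on the
right, and their time derivatives, are $O(\la^{q-\e})$ in $L^r$ by Step~3. Take $r$
close to $2$ and use $W^{2,r}\subset C^1$. This gives
$|\nabla\p_t^jg|\lec\la^{q-\e}$, and hence $|\p_t^jg|\lec\la^{q-\e}\rho$.

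Now apply interior $W^{k,4}$ estimates on balls of radius comparable to $\rho$. Argue
by induction on $k$, for all $j$ at once. The result is
$|\nabla^k\p_t^jg|\lec\la^{q-\e}\rho^{1-k}$, that is, $g\in\cS^{q+1,q}$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Removing the error}

\begin{lemma}\label{lem:stepA}
Let $U$ be an approximation with $F(U)\in\cS^{p-2,p}$ and $p_j(U)\in\cS^p$ for
$1\le j\le4$, where $p\ge2$. Then there is an approximation $U^+$ with
$U^+-U\in\cS^p$ and $F(U^+)\in\cS^{p-1,p}$.
\end{lemma}

\begin{proof}
Choose nonzero radial bump functions $\psi,\psi_0\ge0$. Take $\psi$ compactly
supported, and $\psi_0$ supported in an annulus on which $\chi=1$. Set
\[
 g=\chi P_QF(U)-\mu_0\psi_0(z)Z_0-\sum_{j=1}^4\mu_j\la^{-1}\psi(y)Z_j ,
\]
where the complex numbers $\mu_j(t)$ act through $J$. By orthogonality on circles,
there is a unique choice of the $\mu_j$ for which $g$ satisfies the five conditions
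of Lemma~\ref{lem:inner}. We have $\mu_j\in\cS^p$ for $j\ge1$ by hypothesis, and
$\mu_0\in\cS^p$ by \eqref{eq:int}. Since $F(U)\cdot U=0$ and $U-Q\in\cS^{1,0}$, it
follows that $g-\chi F(U)\in\cS^{p-1,p}$.

Let $h\in\cS^p$ solve $\cL_Q^0h=g$, and replace $w$ by $w-\chi h$. Both $V-Q$ and
$e^{2\gamma}-1$ are in $\cS^{1,0}$. So by \eqref{eq:rule} the new error equals
\[
 F(U)-\chi\cL^0_Qh=(1-\chi^2)F(U)\quad\text{modulo }\cS^{p-1,p}.
\]
The right side vanishes near $o$, so it lies in $\cS^{p-1,p}$ as well.
\end{proof}

\begin{lemma}\label{lem:stepB}
Let $U$ be an approximation with $F(U)\in\cS^{q-1,q}$, where $q\ge2$, and put
$p=q+\frac12$. Then there is an approximation $U^+$ with $U^+-U\in\cS^{q-1,q}$,
$F(U^+)\in\cS^{p-2,p}$ and $p_j(U^+)\in\cS^p$ for $1\le j\le4$.
\end{lemma}

\begin{proof}
Take $h,\ka,\omega,g$ from Proposition~\ref{prop:outer}, and let $U^+$ be given by
Lemma~\ref{lem:vary}. Put $H=\omega\times U+P_Ug$ and
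\[
 \mathcal R=F(U)+\cM_UY[\ka]+\cM_UH .
\]
Then $F(U^+)-\mathcal R\in\cS^{q,q+1}$. This difference lies in $\cS^{p-2,p}$ and
contributes $\cS^{q+1}$ to $p_j$, so it suffices to treat $\mathcal R$.

We have $H\in\cS^q$ and $H-h\in\cS^{q,q+2}$. By \eqref{eq:rot}, \eqref{eq:rule} and
$U-\phi\in\cS^{0,2}$,
\[
 \cM_UH-\cM_\phi h\in\cS^{q-1,q+2}\subset\cS^{p-2,p}.
\]
An element of $\cS^{q-1,q}$ supported in $\{\rho\lec\sqrt\la\}$ belongs to
$\cS^{p-2,p}$, because $\la^q\rho^{-1}\lec\la^p\rho^{-2}$ there. This applies to the
terms of \eqref{eq:O} that contain $\p_t\eta$. On $\operatorname{supp}\eta$,
replacing $\phi$ by $U$ gains a factor $\la$. So \eqref{eq:O} gives
\[
 \cM_\phi h=-\eta\big(F(U)+\cM_UY[\ka]\big)\quad\text{modulo }\cS^{p-2,p}.
\]
What remains of $\mathcal R$ is $(1-\eta)(F(U)+\cM_UY[\ka])$. By the same observation
it lies in $\cS^{p-2,p}$. Thus $\mathcal R\in\cS^{p-2,p}$.

For constant $\ka'$ let $Y'=Y[\ka']$. Both $Y'$ and $\cL_UY'$ are in $\cS^{-1,0}$,
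and
\[
 \ip{\cM_UH}{Y'}=\ip{JD_tH}{Y'}+\ip H{\cL_UY'} .
\]
Inserting $\eta$ in the two integrals on the right changes them by $\cS^p$, since
$\int_{\rho\lec\sqrt\la}\rho^{-1}\lec\sqrt\la$. Replacing $H$ by $h$ and the fields
along $U$ by those along $\phi$ then changes them by $\cS^{q+1}$. The result is
$\ip{JD_th}{\hat Y[\ka']}+\ip h{\Gamma[\ka']}$. So \eqref{eq:G} gives
$\ip{\mathcal R}{Y'}\in\cS^p$.

Finally, by \eqref{eq:E} and \eqref{eq:int}, replacing $E_j$ by $\la^{-1}\chi Z_j$
and the area form by $dx$ changes these pairings by $\cS^p$. Hence
$p_j(U^+)\in\cS^p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Start with Lemma~\ref{lem:first}, apply Lemma~\ref{lem:stepA} with $p=2$, and then
apply Lemmas~\ref{lem:stepB} and~\ref{lem:stepA} in turn. This produces
approximations $U_q$, $q=2,\frac52,3,\dots$, with
\[
 F(U_q)\in\cS^{q-1,q},\qquad U_{q+1/2}-U_q\in\cS^{q-1,q}.
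\]
We sum the corrections by Borel's method. Let $\psi_1$ be smooth, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $U$ be the normalization of
\[
 U_2+\sum_q\psi_1(t-T_q)(U_{q+1/2}-U_q).
\]
Choose $T_q\uparrow\infty$ so fast that, for $q\ge5$, the term of index $q$ and its
derivatives of order at most $q/2$ are bounded by $2^{-q}\la^{q/4}$. Then
$U-U_q\in\cS^{q-1,q}$ for every $q$. By \eqref{eq:rule}, $F(U)\in\cS^N$ for every
$N$.

By \eqref{eq:sizes}, $U-\phi-\chi(Q-e_3)\in\cS^{1,2}$. Hence $|\p_tU|\lec\si$, and
$|K_U|\lec\si$ by Lemma~\ref{lem:K}. Proposition~\ref{prop:exact} below gives a
solution $u$ with $u-U\in\cS^N$ for all $N$. This proves \eqref{eq:glue}.

Suppose that $\phi$ is symmetric. The operation $g\mapsto Rg\circ\iota$ acts on the
family $Q_\theta$ by $\theta_j\mapsto-i^{-j}\theta_j$, and it fixes the first
approximation. All cutoffs are radial. The inverse in Lemma~\ref{lem:inner} and the
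backward solutions in Proposition~\ref{prop:outer} are unique. So every step above
commutes with the operation, and $U$ is symmetric. By
Proposition~\ref{prop:exact}, so is $u$.
\end{proof}

\subsection{Growth of the norms}

Let $u$ be given by Proposition~\ref{prop:glue}. We claim that
\begin{equation}\label{eq:Hs}
 \|u(t)\|_{H^s}\approx\la(t)^{1-s},\qquad s\ge1 .
\end{equation}
The remainder in \eqref{eq:glue} has $H^k$ norm $O(\la^{2-k-\e})$ for each integer
$k\ge1$, and $\|\phi\|_{H^k}\lec\la^{-\e}$. Hence $\|u\|_{H^k}\lec\la^{1-k}$ for
$k\ge2$. Interpolation with the conserved energy gives the upper bound.

For the lower bound, \eqref{eq:glue} shows that
$\|\nabla u\|_{L^2(|z|\le\la)}\ge c>0$. For $1<s<2$, the inequalities of H\"older and
Sobolev bound the left side by $C\la^{s-1}\|u\|_{H^s}$. The lower bound for $s\ge2$
follows by interpolation with $H^1$.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
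Apply Proposition~\ref{prop:glue} to $\phi=\Pi(\bar f)$. Here $\si=\nu$ and
$\xi=\xi_0e^{-\nu t}$. After a translation in time, \eqref{eq:Hs} and
\eqref{eq:glue} give the two statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $\phi$ be admissible and symmetric, and let $u$ be given by
Proposition~\ref{prop:glue}. Symmetry forces $u(t,o)=\pm e_3$, and \eqref{eq:glue}
selects $-e_3$. Since $u\circ\iota^2=u$, also $\nabla u(t,o)=0$.

The rotation $R_1=\mathrm{diag}(1,-1,-1)$ commutes with $R$ and satisfies
$R_1\Pi(v)=\Pi(1/v)$. Consider the solution $R_1u$ in the coordinate $z'=\bar z$.
This change is allowed, since \eqref{eq:sm} does not involve the orientation of
$\Sigma$. The new solution is symmetric with respect to $\iota^{-1}$ and satisfies
\eqref{eq:pin}. As $R_1Q=\Pi(\bar z'^{\,2}/\xi^2)$, \eqref{eq:glue} shows that its
coefficient is
\[
 a'=\xi^{-2}\big(1+O(\la^{1-\e})\big).
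\]
Condition (A1) holds because $\vartheta$ converges and $\si=o(\la^{-2})$. Conditions
(A2) and (A3) follow from \eqref{eq:glue}. So $R_1u$ is again admissible and
symmetric.

Starting from $\Pi(\bar f)$, we can therefore apply Proposition~\ref{prop:glue} $n$
times. Undo the rotations and the changes of coordinate, and translate time. Then
\eqref{eq:glue} and Lemma~\ref{lem:xi} give statement 2.

Put $L_j=\log(1/\la_j)$, so that $\dot L_{j+1}\approx e^{2L_j}$. For every $\e>0$ we
have $1\lec\dot L_j\lec e^{\e L_j}$. Therefore
\[
 e^{(2-\e)L_j}\dot L_j\lec\dot L_{j+1}\lec e^{2L_j}\dot L_j .
\]
Integration gives $\log L_{j+1}=(2+o(1))L_j$. Since $L_1=\nu t+O(1)$, we obtain
$\log^{(n-1)}L_n=(2\nu+o(1))t$. Statement 1 follows from \eqref{eq:Hs} with
$\la=\la_n$.
\end{proof}

\section{Appendix: from approximate to exact solutions}\label{sec:exact}

\begin{proposition}\label{prop:exact}
Let $U\in\cS^0$ be $\bS^2$-valued. Suppose that $\|K_U\|_{L^\infty}\lec\si$ and that
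$F(U)\in\cS^N$ for every $N$. Then \eqref{eq:sm} has a smooth solution $u$, defined
for large $t$, with $u-U\in\cS^N$ for every $N$. If $U$ is symmetric, so is $u$.
\end{proposition}

\begin{proof}
Fix $k\ge3$. Let $u$ be a smooth solution on $[t_1,t_2]$ with $u(t_2)=U(t_2)$. Put
$v=u-U$ and $n=\|v\|_{H^{2k}}$. Below, $M\ge1$ is a sufficiently large exponent
depending only on $k$, and $N$ is arbitrary. Implicit constants do not depend on
$t_1$ or $t_2$. We assume that $t_1$ is large and that
\begin{equation}\label{eq:boot}
 n\le\la^{(2k+1)M}\quad\text{on }[t_1,t_2].
\end{equation}

Call an expression \emph{lower order} if it is a polynomial, with smooth
coefficients, in a map and its spatial derivatives of order at most $2k-1$. Such
derivatives of $v$ are $O(n)$ in every $L^r$, $r<\infty$. So the values of a lower
order expression at $u$ and at $U$ differ in $L^2$ by $O(d)$, where
\[
 d=\la^{-M}\big(\|v\|_{H^{2k-1}}+n^2\big).
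\]
By $\p_tU=U\times\Delta U-U\times F(U)$, we may replace $\p_tU$ by $U\times\Delta U$
throughout, at the cost of $O(\la^N)$.

\smallskip
\textbf{Step 1: the $L^2$ norm.}
Let $x_0=\|P_Uv\|$. Since $U\cdot v=-|v|^2/2$, we have $\|v\|\lec x_0$. Taylor
expansion of $F(U+v)=0$ gives $\|\cM_UP_Uv\|\lec\la^{-M}n^2+\la^N$. By
\eqref{eq:L2},
\begin{equation}\label{eq:low}
 |\dot x_0|\lec\si x_0+\la^{-M}n^2+\la^N .
\end{equation}

\smallskip
\textbf{Step 2: the top derivatives.}
Put $\Theta[u]=\Delta_u^{k-1}(u\times\Delta u)$. Differentiating $F(u)=0$ in time
gives $\cM_u\p_tu=0$. Hence
\[
 \cM_u\Theta[u]=[\cM_u,\Delta_u^{k-1}](u\times\Delta u).
\]
The right side is lower order. Indeed, only $JD_t$ and the potential
$\frac12|\nabla u|^2-K_u$ contribute to the commutator, and $[D_t,D_j]$ is a
curvature term bilinear in $\p_tu$ and $\p_ju$. So the commutator has order at most
$2k-3$. Its coefficients contain at most $2k-3$ spatial derivatives of
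$\p_tu=u\times\Delta u$, and at most $2k-2$ of $\nabla u$. The same identity holds
for $U$, up to $O(\la^N)$.

Let $W=\Theta[u]-P_u\Theta[U]$, a tangent field along $u$, and let $x_1=\|W\|$. The
expression $\cM_uP_u\Theta[U]$ is a polynomial in $u,\nabla u,\nabla^2u$ whose
coefficients are bounded by a power of $1/\la$. So it differs from $\cM_U\Theta[U]$
by $O(d+\la^N)$ in $L^2$. Hence $\|\cM_uW\|\lec d+\la^N$.

By \eqref{eq:boot}, $\|K_u\|_{L^\infty}\lec\si$. Applying \eqref{eq:L2} along $u$ gives
\begin{equation}\label{eq:high}
 |\dot x_1|\lec\si x_1+d+\la^N .
\end{equation}
Since $|u|=1$, the product $u\cdot\Delta^ku$ is lower order. So
$\Delta^ku+u\times\Theta[u]$ is lower order too, and elliptic regularity gives
\begin{equation}\label{eq:coerc}
 n\lec x_1+d .
\end{equation}

\smallskip
\textbf{Step 3: conclusion.}
By interpolation and \eqref{eq:boot}, for any fixed $\delta>0$ and large $t$,
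\[
 d\le\delta n+C_\delta\la^{-2kM}x_0 .
\]
Put $x=x_1+\la^{-2kM}x_0$. Then \eqref{eq:coerc} gives $n+d\lec x$. From
\eqref{eq:boot}, \eqref{eq:low} and \eqref{eq:high} we obtain, after renaming $N$,
\[
 |\dot x|\le C\si x+C_N\la^N,\qquad x(t_2)=0,
\]
where $C$ does not depend on $N$. Since $-\dot\la/\la=(1+o(1))\si$ and $\inf\si>0$,
Gronwall's inequality gives $n\lec\la^N$ for every large $N$. This improves
\eqref{eq:boot} for $t\ge T_k$, where $T_k$ does not depend on $t_2$.

By continuity and the local theory, the solution with $u(t_2)=U(t_2)$ therefore
exists on $[T_3,t_2]$, and is bounded there in $H^6$ uniformly in $t_2$. For each
$k$ it satisfies $\|u-U\|_{H^{2k}}\le C_{k,N}\la^N$ on $[T_k,t_2]$. The local theory
also bounds it in $H^{2k}$ on $[T_3,T_k]$, uniformly in $t_2$.

Let $t_2\to\infty$ along a subsequence. The limit is a smooth solution on
$[T_3,\infty)$ with the same bounds. The bounds on time derivatives of $u-U$ follow
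from the equation. If $U$ is symmetric, each approximating solution is symmetric by
uniqueness, and so is the limit.
\end{proof}

\end{document}
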